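\documentclass[12pt,leqno]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\res}{\mathcal{R}}
\newcommand{\stm}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\pf}{\medskip\noindent\textit{Proof.}\ }
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\title{Moving Multi-Monopoles\\ With Arbitrary Velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Seen from a moving frame, a static monopole is a travelling wave of the Yang-Mills-Higgs equations on Minkowski space, and its \textit{velocity} is a point of hyperbolic space $\mathbb{H}^3$. We show that any finite collection of SU(2) monopoles and antimonopoles of unit charge, with distinct velocities, is the asymptotic state of a finite energy solution without radiation. The paths deviate from straight lines by explicit logarithmic terms. Previously, the relative motion of monopoles had been described rigorously only for slow monopoles of like sign, and for a finite time. The proof glues explicit monopoles of varying mass into a moving Dirac field. The linearized equation is inverted in Sobolev spaces weighted in time, and this requires showing that the monopoles acquire no electric charge.
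\end{abstract}

\section{Velocity and Long Range Forces}

A magnetic monopole at rest can be set in motion by a Lorentz transformation. Its velocity is then a future pointing unit vector, that is, a point of the hyperboloid $\mathbb{H}^3\subset\R^{1,3}$. Monopoles with different velocities move apart, so one expects solutions of the field equations which look like their superposition as $t\to\infty$. Such \textit{multi-solitons} are the asymptotic states presupposed in the scattering theory of monopoles. The obstacle to constructing them is that a monopole has two long range fields, the magnetic field and the gradient of the Higgs field. Their forces cancel for like monopoles at relative rest. Otherwise a force of order $t^{-2}$ remains, and this produces an unbounded displacement.

We fix notation. Points of $\R^{1,3}$ are written $x=(t,\mathbf{x})$, and the metric $\eta$ has signature $(-+++)$. We identify su(2) with $\R^3$, the bracket being the cross product. The Higgs field is treated as an extra spacelike component $A_4=\Phi$ of the connection, with $\partial_4=0$. Thus $D_I=\partial_I+[A_I,\cdot\,]$ and $F_{\mu4}=D_\mu\Phi$. Repeated indices are summed over the ranges
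\[
0\le I,J\le4,\qquad 0\le\mu,\nu\le3,\qquad 1\le a,b\le4,\qquad 1\le i,l\le3 .
\]
The Yang-Mills-Higgs equations (with no Higgs potential) are
\begin{equation}\tag{1.1}
Y(A)_J:=D^IF_{IJ}=0 .
\end{equation}
They conserve the energy $\frac12\int|F|^2\,d\mathbf{x}$, where $|F|^2=\sum_{I<J}|F_{IJ}|^2$. The static monopole $M^m$ of mass $m>0$ and charge $\sigma=\pm1$ is explicit [PS]. With $y\in\R^3$, $r=|y|$ and $n=-\sigma y/r$, it is
\begin{equation}\tag{1.2}
M^m_0=0,\qquad M^m_i=-\Big(1-\frac{mr}{\sinh mr}\Big)[n,\partial_in],\qquad M^m_4=\Phi^m=\Big(m\coth mr-\frac1r\Big)n .
\end{equation}
Its energy is $4\pi m$. It satisfies the Bogomolny equation $F^{-\sigma}=0$, where $F^\pm$ are the self-dual and anti-self-dual parts of $(F_{ab})$.

Now choose distinct velocities $v_1,\dots,v_k\in\mathbb{H}^3$, signs $\sigma_j=\pm1$ and points $z_j^0\in\R^{1,3}$. Let $d_{jj'}$ be the hyperbolic distance between $v_j$ and $v_{j'}$, and let $e_{jj'}$ be the unit tangent vector to $\mathbb{H}^3$ at $v_j$ which points away from $v_{j'}$. Put
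\begin{equation}\tag{1.3}
c_j=\sum_{j'\ne j}\frac{e_{jj'}}{\cosh d_{jj'}+\sigma_j\sigma_{j'}} .
\end{equation}
For large $t$, let $\mathbf{x}_j(t)$ be the position at time $t$ of the curve
\begin{equation}\tag{1.4}
\tau\mapsto\tau v_j+c_j\log\tau+z_j^0\qquad(\tau\text{ large}).
\end{equation}
Let $M_{j,t}$ be the monopole of mass one, charge $\sigma_j$ and velocity $v_j$ whose center at time $t$ is $\mathbf{x}_j(t)$, and let $F_{j,t}$ be its curvature. We prove the following.

\stm{\underline{Theorem.}} For every such choice there are $T,\delta_0,C>0$ and a smooth finite energy solution $A$ of (1.1) on $\{t\ge T\}$, with $|\Phi|\to1$ at spatial infinity, having this property. Let $B_j(t)$ be the ball of radius $\delta_0t$ about $\mathbf{x}_j(t)$ at time $t$. In suitable gauges over these disjoint balls, $\sup_{B_j(t)}|A-M_{j,t}|\to0$ and
\begin{equation}\tag{1.5}
\sum_{j=1}^k\int_{B_j(t)}|F-F_{j,t}|^2\,d\mathbf{x}+\int_{\R^3\setminus\bigcup B_j(t)}|F|^2\,d\mathbf{x}\le\frac Ct .
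\end{equation}

The velocities need not be small, far apart or symmetric. By (1.5) there is no radiation, and the energy is exactly $4\pi\sum v_j^0$. The magnetic charge is $\sum\sigma_j$. A monopole and an antimonopole moving in opposite directions therefore give:

\stm{\underline{Corollary.}} For every $E>8\pi$ there is a solution of (1.1) on a half space $\{t\ge T\}$, with magnetic charge zero and energy $E$, which does not disperse: $\liminf_{t\to\infty}\sup_{\mathbf{x}}|F|>0$.

\medskip
Static multi-monopoles were constructed on $\R^3$ by Taubes [JT], and on $\mathbb{H}^3$, for arbitrary mass, by Sibner and Sibner [SS]. For the evolution equations, global existence is due to Eardley and Moncrief [EM] and, for monopole data, to Burzlaff and O'Murchadha [BO]. The forces between monopoles were computed formally by Manton [M1, M3], and (1.3) expresses the same balance of scalar and magnetic forces at relativistic speeds. Manton also proposed [M2] that slow monopoles follow geodesics of the moduli space (see [AH]). Stuart [St] justified this for speeds of order $\epsilon$ over times of order $1/\epsilon$. To our knowledge, no solution of (1.1) asymptotic to two or more separating monopoles was known.

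For scalar equations, multi-solitons have been constructed by solving backwards from infinity. See Merle [Me], C\^ote and Mu\~noz [CM] for exponentially decaying solitons, and Martel and Merle [MM] for the critical wave equation in dimension five. The closest work is that of Kadar [K], who treats scalar wave equations in dimension three whose solitons decay like $1/r$, and also finds logarithmically corrected paths. In the abelian Higgs model, the asymptotic stability of a single vortex is studied in [LPPSS]. Our theorem says nothing about stability, uniqueness or dyons. It does suggest the following.

\stm{\underline{Conjecture.}} Multi-solitons exist whose constituents are arbitrary static monopoles and antimonopoles of mass one, of any charges, with any distinct velocities.

\medskip
Our plan is that of [SS], carried over to spacetime. Explicit monopoles are glued into a sum of Dirac monopoles, and the result is perturbed to a solution in a weighted space, the unweighted linear estimate being false. Here the weight is a large power of $t$, so the approximate solution must be very accurate. To make it so we alternate between an elliptic problem near each monopole and a wave equation between them. This idea is taken from Kadar [K], who follows Hintz [H]. What is particular to monopoles is the treatment of the gauge freedom and the electric charge, and an energy estimate which uses the classical Dirac factorization of the Hessian (see [T]) with different chiralities in different regions.

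Section 2 contains the gluing and the computation of the force. In Section 3 the error is removed to all orders. In Section 4 we show that the monopoles are electrically neutral and deduce a sharp curvature bound. This bound gives the linear estimate of Section 5, and a contraction argument in Section 6 finishes the proof.

\section{The Approximate Solution}

Let $(\tau_j,y_j)$ be oriented inertial coordinates with origin $0$ and time axis $v_j$, and let $r_j=|y_j|$. We drop $j$ when working near one monopole. Fix $\delta>0$ so small that the cones $\{r_j\le3\delta\tau_j\}$ lie strictly inside the light cone, meet only at $0$, and satisfy $r_j=\min_{j'}r_{j'}$. By \textit{the cones} we mean the smaller sets $\{r_j\le2\delta\tau_j\}$. In each we use a cutoff $\chi$, a smooth function of $r/\tau$ with values in $[0,1]$, equal to $1$ for $r\le\delta\tau$ and to $0$ for $r\ge2\delta\tau$.

Let $s$ be the Euclidean length of $x$, and let $\rho=\min_j(1+r_j^2)^{1/2}$. Until Section 5, all fields are defined for $t\ge0$ and $s$ sufficiently large. In the cones $s$, $t$ and $\tau$ are comparable. Away from the sets $\{r_j<\delta\tau_j\}$, $\rho$ is comparable to $s$.

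Dropping the exponentially small terms in (1.2) gives the Dirac monopole $\bar M^m$. For it $n$ is parallel, the Higgs field is $(m-1/r)n$, and $(F_{\mu\nu})=Gn$, where $G$ is $\sigma$ times the pullback by $y/r$ of the area form of $S^2$. For abelian fields (1.1) is linear. Hence, outside the cones, we have an exact abelian solution with curvature $\sum G_j$ and Higgs field $1-\sum1/r_j$.

Near the $j$th cone, write the field of the other monopoles as a five-component potential $\omega$:
\[
d(\omega_\mu dx^\mu)=\sum_{j'\ne j}G_{j'},\qquad\omega_4=-\sum_{j'\ne j}1/r_{j'} .
\]
Integrating radially in $y$, we may take $\omega_\mu$ homogeneous of degree $-1$ and zero on $y=0$. Put
\[
m(\tau)=1+\omega_4(\tau,0),\qquad\hat\omega=\omega-\omega_4(\tau,0)\,dx^4 .
\]
Then $m-1$ is a constant multiple of $1/\tau$, and $\hat\omega=O(r/\tau^2)$. Let $N$ be $n$ times a cutoff in $r$ which vanishes for $r\le1$ and equals $1$ for $r\ge2$. For $r\le3\delta\tau$ define
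\begin{equation}\tag{2.1}
A^\circ=\chi M^{m(\tau)}+(1-\chi)\bar M^{m(\tau)}+\hat\omega N .
\end{equation}
On the simply connected shell $2\delta\tau\le r\le3\delta\tau$ this is abelian, with the same curvature and Higgs field as the exterior solution. The two are therefore gauge equivalent there, and we glue them. The section $N$ extends outside the cones as the parallel unit section. In the cones we always use the gauge of (2.1). We write $M=M^1$, and $\nabla$ for its covariant derivative. Note that $\nabla_aN$ decays exponentially in $r$.

Errors will be measured by two decay rates, $p$ at the monopoles and $q$ between them. A function $h$ belongs to $S^{p,q}$ if, for every $\epsilon>0$ and all derivatives,
\begin{equation}\tag{2.2}
|\partial_\tau^\ell\partial_y^\gamma h|\le Cs^{\epsilon-p-\ell}\rho^{\,p-q-|\gamma|}\ \text{ in the cones},\qquad|\partial_x^\gamma h|\le Cs^{\epsilon-q-|\gamma|}\ \text{ outside them}.
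\end{equation}
Put $S^{p,\infty}=\bigcap_qS^{p,q}$. For functions of $\tau$ alone we write $S^p$ for $S^{p,p}$. A field is \textit{negligible} if it lies in $S^{p,p}$ for every $p$. An su(2) valued field belongs to $S^{p,q}$ if its components have the form $hN+w$, where $h\in S^{p,q}$, and $w$ has entries in $S^{p,\infty}$ and vanishes outside the cones. We also use this notation for fields defined on a single cone. The classes decrease as $p$ or $q$ increases, and where $r\ge\delta\tau$ they depend only on $q$. Orders add under multiplication by functions, and
\begin{equation}\tag{2.3}
\partial_\tau S^{p,q}\subset S^{p+1,q+1},\qquad\nabla_aS^{p,q}\subset S^{p,q+1},\qquad[S^{p,q},S^{p',q'}]\subset S^{p+p',\infty}.
\end{equation}
In each cone, $A^\circ-M\in S^{1,1}$ and $A^\circ-M^{m(\tau)}\in S^{2,1}$.

The translations and the phase rotation of $M$ give four Jacobi fields $\zeta^a\in S^{0,2}$, with components $\zeta^a_b=F_{ab}(M)$ and $\zeta_0^a=0$. By the Bogomolny equation they are pointwise orthogonal, and $\int|\zeta^a|^2dy=4\pi$ for each $a$. If $f$ is supported in the cones, its \textit{force} on a given monopole is
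\[
\Pi_a(f)(\tau)=\int_{r\le2\delta\tau}\ip{f_b}{\zeta^a_b}\,dy .
\]
Since $\int_{r\le2\delta\tau}\rho^{-3}dy=O(\log\tau)$,
\begin{equation}\tag{2.4}
f\in S^{p,p+1}\quad\text{implies}\quad\Pi(f)\in S^p .
\end{equation}
In the $j$th cone we regard $c=c_j$ as a vector in $\R^3=v_j^\perp$.

\stm{Proposition 2.5.} The error $f^\circ=Y(A^\circ)$ is supported in the cones, where
\[
|\partial_\tau^\ell\partial_y^\gamma f^\circ|\le C\tau^{-2-\ell}e^{-r/2}.
\]
Modulo $S^3$, one has $\Pi_i(f^\circ)=4\pi c^i\tau^{-2}$ and $\Pi_4(f^\circ)=0$.

\pf For $r\ge\delta\tau$, $A^\circ$ is exponentially close to the abelian solution, and for $r\ge2\delta\tau$ equal to it. For $r\le\delta\tau$, $f^\circ$ is a polynomial in $\hat\omega$, $m'$ and their derivatives, with coefficients depending on $m$ and $y$. It has no constant term, since $M^m$ is a solution for constant $m$. For $r\ge2$, replacing $M^m$ by $\bar M^m$ changes the coefficients by $O(e^{-3r/4})$ and makes the sum zero. This proves the estimate.

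Let $P$ be the linearization at $M$ of the static operator $D_aF_{ab}$, and let $\tau^{-2}\omega^{(1)}(y)$ be the part of $(\hat\omega_a)$ which is linear in $y$. The difference $f^\circ_b-\tau^{-2}P(\omega^{(1)}N)_b$ is both $O(\tau^{-3}\rho^C)$ and $O(\tau^{-2}e^{-r/2})$, with corresponding bounds on derivatives. So it lies in $S^{3,\infty}$.

For any static field the Bianchi identity gives
\[
\ip{D_{a'}F_{a'b}}{F_{ab}}=\partial_iT_{ia},\qquad T_{ia}=\ip{F_{ib}}{F_{ab}}-\tfrac12\delta_{ia}|F|^2 .
\]
Linearizing at $M$ in the direction $\tau^{-2}\omega^{(1)}N$, we see that $\Pi_a(f^\circ)$ is, modulo $S^3$, the flux at infinity of the variation $\dot T_{ia}$. For large $r$ everything is abelian up to exponentially small terms. The background has Higgs gradient $y/r^3$ and magnetic field $\sigma y/r^3$. The variation has constant Higgs gradient $H$ and constant magnetic field $B$, namely those of $\omega$ at $y=0$. This gives
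\[
(y_i/r)\,\dot T_{il}=(H_l-\sigma B_l)/r^2,\qquad(y_i/r)\,\dot T_{i4}=0 .
\]
It remains to compute $H$ and $B$. With $d=d_{jj'}$ and $e=e_{jj'}$ we have
\[
r_{j'}^2=r^2-\tau^2+(\tau\cosh d+y\cdot e\,\sinh d)^2 .
\]
So the monopole $j'$ contributes $e\cosh d/(\tau\sinh d)^2$ to $H$. It contributes $\sigma_{j'}e/(\tau\sinh d)^2$ to $B$, since a boost does not change the magnetic field along its own direction. As $(\cosh d-\sigma_j\sigma_{j'})(\cosh d+\sigma_j\sigma_{j'})=\sinh^2d$, we get $H-\sigma_jB=c_j\tau^{-2}$. \done

This force has to be balanced by acceleration, which we introduce by a change of coordinates. For each cone let $\alpha(\tau)\in\R^3$ satisfy
\begin{equation}\tag{2.6}
\alpha+c\,\tau^{-2}\in S^3 .
\end{equation}
Let $e_\mu(\tau)$ be the orthonormal frame with $e_0'=\alpha_ie_i$ and $e_i'=\alpha_ie_0$ which tends to the rest frame of $v_j$. Then $e_0=v_j+c_j/\tau$ modulo $S^2$. So there is a unique curve $z(\tau)$ with $z'=e_0$ which agrees with (1.4) modulo $S^1$. Define
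\[
\psi(x)=x+\chi\cdot\big(z(\tau)+y_ie_i(\tau)-x\big)
\]
in the cones, and $\psi(x)=x$ outside. Since $d\psi$ tends to the identity, $\psi$ is a diffeomorphism for large $s$. The flat metric $g=\psi^*\eta$ equals $\eta$ outside the cones, and
\begin{equation}\tag{2.7}
g=-V^2d\tau^2+dy^2,\qquad V=1+\alpha\cdot y\qquad(r\le\delta\tau).
\end{equation}
Thus $g-\eta\in S^{2,1}$. A change of $\alpha$ by an element of $S^p$, $p\ge3$, changes $e_\mu$ by $S^{p-1}$, $z$ by $S^{p-2}$ and $g$ by $S^{p,p-1}$.

We write $Y(A,\alpha)$ for the operator (1.1) in the metric $g$. If it vanishes, then $\psi_*A$ solves (1.1). We also allow $\alpha=0$, meaning that $\psi$ is the identity.

\stm{Lemma 2.8.} Let $A-A^\circ\in S^{2,2}$ and $\lambda\in S^p$. Suppose either that $p\ge3$ and $\alpha$ satisfies (2.6), or that $p=2$, $\alpha=0$ and $\lambda=-c\,\tau^{-2}$. Then $Y(A,\alpha+\lambda)-Y(A,\alpha)$ is supported in the cones and equals $\chi\lambda_i\zeta^i$ modulo $S^{p+1,p+2}$.

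\pf The difference is a linear combination of the components of $DF$ and $F$, with coefficients in $S^{p,p-1}$ and $S^{p,p}$ respectively. These components differ from those of $M$ by $S^{1,3}$ and $S^{1,2}$, so we may replace $A$ by $M$. For $r\le\delta\tau$, (2.7) gives $Y(M,\alpha)=V^{-1}\alpha_i\zeta^i$, and the claim follows. For $r\ge\delta\tau$ every term is in $S^{p,p+2}$, which there equals $S^{p+1,p+2}$. \done

\section{The Perturbation Problem}

To deal with gauge invariance we add an auxiliary su(2) valued function $\varphi$, which will turn out to be negligible. Call $(A,\varphi,\alpha)$ \textit{admissible} if $A-A^\circ$ and $\varphi$ lie in $S^{2,2}$ and (2.6) holds. Its residual is
\[
\res(A,\varphi,\alpha)=Y(A,\alpha)+D\varphi .
\]
With derivatives taken with respect to $A$ and $g$, one has $D^JY_J=0$ identically. Hence
\begin{equation}\tag{3.1}
D^JD_J\varphi=D^J\res_J .
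\end{equation}
Near a monopole the relevant linear operators are
\[
\Delta_M=\nabla_a\nabla_a,\qquad(Lu)_0=\Delta_Mu_0,\qquad(Lu)_b=\Delta_Mu_b+2[u_a,F_{ab}(M)] .
\]
We have $L\zeta^a=0$. Between the monopoles the relevant operator is the flat wave operator $\Box$. Let $\operatorname{div}u=D^Iu_I$, computed with $A^\circ$ and $\eta$.

\stm{Lemma 3.2.} Let $(A,\varphi,\alpha)$ be admissible and let $u\in S^{p,q}$, $q\ge p\ge2$. Replacing $(A,\varphi)$ by $(A+u,\varphi+\operatorname{div}u)$ changes $\res$ by $(\Box\ip uN)N$ outside the cones. In each cone the change is
\[
-\partial_\tau^2u+Lu\quad\text{modulo }S^{p+1,q+3},
\]
and $-\partial_\tau^2u+Lu=(\Box\ip uN)N$ modulo $S^{p,\infty}$. The same formulas, with $\Delta_M$ in place of $L$, hold for $D^JD_J$ acting on su(2) valued functions in $S^{p,q}$.

\pf The linearization of $Y_J$ is $D^ID_Iu_J+2[u^I,F_{IJ}]-D_JD^Iu_I$, and the change in $\varphi$ cancels the last term. This gives the stated operators at an abelian field and at $(M,\eta)$. The remaining terms in a cone are of two kinds. Those containing a bracket of $u$ with $A-M$, $\varphi$ or $u$ (or of their derivatives) lie in $S^{p+1,\infty}$ by (2.3). Those containing $g-\eta$ lie in $S^{p+2,q+3}$. The comparison with $\Box$ holds because $\nabla_aN$ and $[N,F_{ab}(M)]$ decay exponentially. \done

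We now invert the two model operators. For a function $h$ supported in the cones, its advanced potential is
\[
\mathcal Gh(t,\mathbf{x})=-\frac1{4\pi}\int\frac{h(t+|\mathbf{x}-\mathbf{x}'|,\mathbf{x}')}{|\mathbf{x}-\mathbf{x}'|}\,d\mathbf{x}' .
\]
The future light cone of a point with $t\ge0$ meets the cones only at times comparable to $s$. So the integral is over a compact set, $\mathcal G$ commutes with derivatives, and $\Box\mathcal Gh=\mathcal G\Box h=h$. We call functions of the form $\mathcal Gh$ \textit{advanced}. They include all functions supported in the cones, and they are closed under differentiation.

\stm{Lemma 3.3.} If $h\in S^{p,q}$ is supported in the cones and $2\le q-p\le3$, then $\mathcal Gh\in S^{p,q-2}$.

\pf We may assume that $h$ is supported in one cone and, by Lorentz invariance, use its rest coordinates. Put $\beta=q-p$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Then
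\[
|\mathcal Gh|\le Cs^{\epsilon-p}\int_{|y'|\le Cs}\frac{\langle y'\rangle^{-\beta}}{|y-y'|}\,dy'\le Cs^{2\epsilon-p}\langle y\rangle^{2-\beta}.
\]
Each $\tau$ derivative falls on $h$ and gains $s^{-1}$. To estimate $y$ derivatives at a point $y$, split $h$ by a cutoff supported within distance $\langle y\rangle/2$ of that point. In the near part, put the derivatives on the source. In the far part, differentiate $|y-y'|$ in the kernel and in the time argument. In both cases each derivative gains $\langle y\rangle^{-1}$. Outside the given cone $\langle y\rangle$ is comparable to $s$, so these bounds give (2.2) there as well. \done

For any connection on $\R^4$, the operators $\mathcal D_\pm u=(d_A^*u,\sqrt2\,d_A^\mp u)$ on 1-forms can be written as $\gamma_a^\pm D_au$ with constant real $4\times4$ matrices. The Weitzenb\"ock formula says that, for $\gamma=\gamma^\pm$,
\begin{equation}\tag{3.4}
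\gamma_a^T\gamma_b+\gamma_b^T\gamma_a=2\delta_{ab},\qquad\tfrac12\gamma_a^T\gamma_b[F_{ab},u]=W^\pm u,\qquad(W^\pm u)_b:=2[u_a,F^\pm_{ab}] .
\end{equation}
In particular $L=-\mathcal D_\sigma^*\mathcal D_\sigma$ on the components $u_a$. We use one known fact about this operator: \textit{at a monopole of unit charge on $\R^3$, the $L^2$ kernel of $\mathcal D_\sigma$ has real dimension four} ([T]; see also [AH, Chapter 3]). It is therefore spanned by the $\zeta^a$.

Let $X^\beta$ be the Fr\'echet space of fields $hN+w$ on $\R^3$ with $\partial^\gamma h=O(\rho^{-\beta-|\gamma|})$ for all $\gamma$ and $w$ of Schwartz class. Fix smooth compactly supported forms $\xi^a$ with $\int\ip{\xi^a}{\zeta^b}=\delta_{ab}$.

\stm{Lemma 3.5.} Let $2<\beta<3$. Then $\Delta_M:X^{\beta-2}\to X^\beta$ is an isomorphism. If $f\in X^\beta$ is orthogonal to the $\zeta^a$, then $Lu=f$ has a unique solution $u\in X^{\beta-2}$ orthogonal to the $\xi^a$, and $u$ depends continuously on $f$.

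\pf Both operators send $hN$ to $(\Delta h)N$ plus a Schwartz field. The Newtonian potential takes functions of order $-\beta$ to functions of order $2-\beta$. Also, $LX^{\beta-2}$ is orthogonal to the $\zeta^a$, by integration by parts. So for existence we may assume that $f$ is Schwartz.

Complete $C_0^\infty$ in the norm $(\sum_a\|\nabla_au\|_{L^2}^2)^{1/2}$ to a Hilbert space $\mathcal H$. By the inequalities of Kato, Sobolev and Hardy, this norm controls $\|u\|_{L^6}$ and $\|u/\rho\|_{L^2}$. It also controls $\|[N,u]\|_{L^2}$. The quadratic form of the zero order term of $L$ is pointwise $O(\rho^{-2}|[N,u]|^2+\rho^{-4}|u|^2)$, so it is compact on $\mathcal H$. Hence $\Delta_Mu=f$ is uniquely solvable in $\mathcal H$, and the Fredholm alternative holds for $L$.

A solution in $\mathcal H$ with Schwartz right side lies in $X^1$. Indeed, it tends to zero with all its derivatives, by local elliptic estimates. For large $r$ its part $u^\perp$ orthogonal to $n$ satisfies $\Delta|u^\perp|\ge\frac12|u^\perp|-O(r^{-\infty})$. By the maximum principle $u^\perp$ decays rapidly, and so do its derivatives. Finally $\ip uN$ is the Newtonian potential of a Schwartz function.

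If $u\in\mathcal H$ and $Lu=0$, then $u_0=0$ and $\mathcal D_\sigma u=0$. The leading term of $\ip uN$ is a constant vector divided by $r$, and it must vanish because the symbol of $\mathcal D_\sigma$ is invertible. So $u\in L^2$, and $u$ is a combination of the $\zeta^a$. This proves existence. A homogeneous solution in $X^{\beta-2}$ has $\Delta\ip uN$ Schwartz, so it lies in $X^1\subset\mathcal H$. This proves uniqueness. Continuity follows from the closed graph theorem. \done

Lemma 2.8 lets us adjust three components of the force. The fourth is adjusted by turning the phase of the monopole.

\stm{Lemma 3.6.} Let $(A,\varphi,\alpha)$ be admissible, let $p\ge3$, and for each cone let $\lambda_1,\dots,\lambda_4\in S^p$. One can change $\alpha$ by an element of $S^p$, and $A$ by an element of $S^{p-1,p-1}$, so that the change in $\res$ is supported in the cones and equals $\chi\lambda_a\zeta^a$ modulo $S^{p+1,p+2}$.

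\pf By Lemma 2.8 only $\lambda_4$ needs attention. Take $\theta\in S^{p-2}$ with $\theta''=-\lambda_4$, and add to $A$ the form
\[
w=d(\theta\chi)\,\Phi^{m(\tau)}\in S^{p-1,p-1}.
\]
For $r\ge\delta\tau$ the curvature changes by $d(m-1/r)\wedge d(\theta\chi)\,n$, up to negligible terms. So $\res$ changes there by an element of $S^{p+1,p+2}$.

For $r\le\delta\tau$ we have $w=\theta'\Phi^md\tau$. Since $A-M^{m(\tau)}$, $\varphi$ and $g-\eta$ lie in $S^{2,1}$, we may compute at $A=M^{m(\tau)}$, $\varphi=0$, $g=\eta$, with an error in $S^{p+1,p+2}$. The new electric field is $F_{0b}=m'\partial_mM^m_b-\theta'D_b\Phi^m$. The component $Y_0$ is unchanged, because $D_aD_a\Phi^m=0$. The component $Y_b$ changes by
\[
\partial_\tau(\theta'D_b\Phi^m)-\theta'[\Phi^m,F_{0b}] .
\]
As $2p-2\ge p+1$, this is $\theta''\nabla_b\Phi^1=\lambda_4\zeta^4_b$ modulo $S^{p+1,\infty}$. \done

\stm{Proposition 3.7.} There are $A$ and $\alpha$, with $A-A^\circ\in S^{2,2}$ and (2.6), such that $Y(A,\alpha)$ is negligible.

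\pf For each integer $p\ge2$ we construct an admissible triple $(A_{(p)},\varphi_{(p)},\alpha_{(p)})$ for which $\res$ is supported in the cones, $\ip\varphi N$ is advanced, and
\begin{equation}\tag{3.8}
\res\in S^{p,p+2},\qquad\Pi(\res)\in S^{p+1},\qquad\varphi\in S^{p,p+1}.
\end{equation}
For $p=2$ take $(A^\circ,0,-c\,\tau^{-2})$. The forces in Proposition 2.5 and Lemma 2.8 cancel modulo $S^3$, so (3.8) holds. We pass from $p$ to $p+1$ in four steps.

\medskip
(i) \textit{The far field.} Apply Lemma 3.2 with $u=-(\mathcal G\ip\res N)N$, which lies in $S^{p,p}$ by Lemma 3.3. The new residual is supported in the cones and lies in $S^{p,p+3}$. Both $\partial_\tau^2u$ and $(1-\chi)$ times the change in $\res$ lie in $S^{p+1,p+2}$. By (2.4) the force therefore changes, modulo $S^{p+1}$, by
\[
\int\ip{Lu}{\chi\zeta^a}\,dy=\int\ip u{L(\chi\zeta^a)}\,dy .
\]
Here $L(\chi\zeta^a)$ lies in $S^{4,4}$ and is supported in $\delta\tau\le r\le2\delta\tau$. So the force remains in $S^{p+1}$.

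\medskip
(ii) \textit{The near field.} In each cone, and for each $\tau$, use Lemma 3.5 to solve
\[
L\tilde u=-\res+\Pi_a(\res)\xi^a .
\]
For every $\beta<3$, the $X^\beta$ seminorms of the $\ell$th $\tau$ derivative of the right side are $O(\tau^{\epsilon-p-\ell})$. The solution does not depend on $\beta$. Taking $\beta$ close to $3$ shows that $u=\chi\tilde u\in S^{p,p+1}$. Apply Lemma 3.2 with this $u$. Modulo $S^{p+1,p+4}$, the new residual is
\[
(1-\chi)\res+\Pi_a(\res)\xi^a+[L,\chi]\tilde u-\partial_\tau^2u ,
\]
so it lies in $S^{p+1,p+3}$. After (i) and (ii) we still have $\varphi\in S^{p,p+1}$, and $\ip\varphi N$ is still advanced.

\medskip
(iii) \textit{The auxiliary field.} By (3.1), $D^JD_J\varphi$ lies in $S^{p+1,p+4}$ and is supported in the cones. Lemma 3.2 then gives $\Delta_M(\chi\varphi)\in S^{p+1,p+3}$. Lemma 3.5, with $\beta$ close to $2$, gives $\chi\varphi\in S^{p+1,p+1}$, and hence $\varphi\in S^{p+1,p+1}$. By Lemma 3.2 again, $\Box\ip\varphi N$ lies in $S^{p+1,p+4}$ and is supported in the cones. Since $\ip\varphi N$ is advanced, Lemma 3.3 shows that $\varphi\in S^{p+1,p+2}$.

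\medskip
(iv) \textit{The force.} Apply Lemma 3.6 at order $p+1$, with $\lambda=-\Pi(\res)/4\pi\in S^{p+1}$. The residual stays in $S^{p+1,p+3}$, and by (2.4) its force is now in $S^{p+2}$. This is (3.8) for $p+1$.

\medskip
Altogether $A$ has changed by an element of $S^{p,p}$, and $\alpha$ by an element of $S^{p+1}$. As in Borel's lemma, cut off the $p$th changes to $s\ge s_p$ and $\tau\ge s_p$ respectively, with $s_p$ increasing rapidly, and sum them. This gives $A$ and $\alpha$ with $A-A_{(p)}\in S^{p,p}$ and $\alpha-\alpha_{(p)}\in S^{p+1}$ for every $p$. By (3.8), $Y(A_{(p)},\alpha_{(p)})=\res-D\varphi_{(p)}\in S^{p,p}$. Hence $Y(A,\alpha)\in S^{p,p}$ for every $p$. \done

\section{The Absence of Electric Charge}

Fix $A=A^\circ+w$ and $\alpha$ as in Proposition 3.7. The factor $s^\epsilon$ in (2.2) has been harmless so far. In the electric field or in $F^{-\sigma}$, however, it would spoil the polynomial bound of the next section. We now remove it from these components.

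\stm{Proposition 4.1.} Everywhere $|F|\le C\rho^{-2}$. In each cone, $F_{a0}$ and $F^{-\sigma}$ are $O(\tau^{-2})$.

\pf These bounds hold for $A^\circ$ by (2.1). Since $w\in S^{2,2}$, the curvature changes by $O(s^{\epsilon-2}\rho^{-1})$. This proves the first bound, and also the other two where $r\ge R:=\tau^{1/2}$. Moreover, up to $O(\tau^{-2})$,
\[
F_{a0}=\nabla_aw_0,\qquad F^{-\sigma}=Z:=(\nabla_aw_b-\nabla_bw_a)^{-\sigma}.
\]
Put $f=(\Delta_Mw_0,Pw)$, with $P$ as in Proposition 2.5. As in Lemma 3.2,
\[
Y(A,\alpha)-Y(A^\circ,\alpha)=f\quad\text{modulo }S^{3,4}.
\]
The first term is negligible. The second is estimated with no loss of $\epsilon$ by Proposition 2.5 and (2.7), since $\alpha=O(\tau^{-2})$ and $\alpha'=O(\tau^{-3})$. We obtain
\begin{equation}\tag{4.2}
|f|+\rho\sum_a|\nabla_af|\le C\tau^{-2}\rho^{-2}\qquad(r\le2R).
\end{equation}
We work at fixed $\tau$, using Kato's inequality and a barrier:
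\begin{equation}\tag{4.3}
\Delta|u|\ge-|\Delta_Mu|,\qquad\Delta\rho^{-1/2}\le-\tfrac14\rho^{-5/2}.
\end{equation}

By the Bianchi identity, $D_aF_{ab}=2D_aF_{ab}^{-\sigma}$, so $(Pw)_b=2\nabla_aZ_{ab}$. Since $F^{-\sigma}(M)=0$, the Weitzenb\"ock formula for 2-forms gives
\[
\Delta_MZ=(\nabla_af_b-\nabla_bf_a)^{-\sigma}=O(\tau^{-2}\rho^{-3}).
\]
As $Z=O(\tau^{-2})$ on $r=R$, the maximum principle and (4.3) give the same bound inside.

Next let $\tilde w$ be $w_0$ cut off between $r=R$ and $r=2R$. By (4.2), including the term $a=4$, and since $w_0\in S^{2,2}$,
\[
\Delta_M\tilde w=h\Phi^1+O(\tau^{-2}\rho^{-3}),
\]
where $h$ is a compactly supported function with $|h|\le C\tau^{-2}\rho^{-3/2}$. Let $U$ be the decaying solution of $\Delta U=h$, and put $q=U(0)$. Then $|dU|\le C\tau^{-2}\rho^{-1/2}$ and $|q|\le C\tau^{-2}R^{1/2}$. Since $\Delta_M\Phi^1=0$,
\[
\Delta_M(\tilde w-U\Phi^1)=O(\tau^{-2}\rho^{-5/2}).
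\]
By (4.3) and interior estimates, $\tilde w-U\Phi^1$ and its first derivatives are $O(\tau^{-2})$. Also $|U-q|\,|\nabla\Phi^1|=O(\tau^{-2})$. Therefore
\begin{equation}\tag{4.4}
F_{a0}=q(\tau)\nabla_a\Phi^1+O(\tau^{-2})
\end{equation}
for $r\le R$. This also holds for $r\ge R$, where every term is $O(\tau^{-2})$.

The coefficient $q$ is an electric charge, and we estimate it by charge conservation. Let $j^\mu=\sqrt{-g}\,\ip{F^{I\mu}}{D_IN}$. This current lies in $S^{0,\infty}$, vanishes outside the cones, and satisfies
\[
\partial_\nu\big(\sqrt{-g}\,\ip{F^{\nu\mu}}N\big)=\sqrt{-g}\,\ip{Y^\mu}N+j^\mu .
\]
So $\partial_\mu j^\mu$ is negligible, and the integral $\mathcal Q(\tau)=\int j^0dy$ over a section of the cone has negligible derivative. Integration by parts gives $\int\ip{\nabla_a\Phi^1}{\nabla_aN}\,dy=4\pi$. Hence (4.4) gives
\[
\mathcal Q=-(4\pi+o(1))\,q+O(\tau^{-2}).
\]
In particular $\mathcal Q\to0$, so $\mathcal Q$ itself is negligible. Thus $q=O(\tau^{-2})$. \done

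\section{The Linear Estimate}

We now push $A$, and the functions $\tau$, $y$ and $\rho$, forward by $\psi$, keeping their names. From here on the metric is $\eta$ and $t\ge T$, with $T$ large. The bundle over this half space is trivial, so $A$ is an SU(2) configuration. The fields $\Phi$ and $F$ are bounded with all their covariant derivatives. The error $Y(A)$ and all its covariant derivatives decay faster than any power of $s$. The operators to be estimated are
\[
\Box_A=D^ID_I\ \text{ on functions},\qquad(\mathcal Lu)_J=\Box_Au_J+2[u^I,F_{IJ}]\ \text{ on forms}.
\]

Let $\kappa=\min(1,\rho/t)$. Then $\kappa\ge1/t$, $|d\kappa|\le C/t$ and, by Proposition 4.1,
\begin{equation}\tag{5.1}
\kappa^2|F|\le Ct^{-2}.
\end{equation}
Let $\tilde\chi_j$ be a cutoff like $\chi$, equal to $1$ for $r\le\delta\tau/2$ and to $0$ for $r\ge\delta\tau$. We choose an oriented orthonormal frame $E_\mu$ as follows. Write the frame $e_\mu(\tau)$ of Section 2 as $\exp\Xi(\tau)$ applied to the rest frame of $v_j$, where $\Xi=O(1/\tau)$. Let $\Gamma$ be a smooth path of frames, parametrized by $[0,1]$, from the standard frame to that rest frame. Take $E=\exp(\tilde\chi_j\Xi)\Gamma(\tilde\chi_j)$ for $r\le\delta\tau$, and the standard frame elsewhere. Then
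\begin{equation}\tag{5.2}
|E|\le C,\qquad|\partial E|\le C\kappa/t,\qquad|\partial^2E|\le Ct^{-2}.
\end{equation}
Put $E_4=\partial_4$. Until Corollary 5.7, indices refer to this frame.

Let $\chi_+$ be the sum of the $\tilde\chi_j$ with $\sigma_j=1$, and let $\chi_-=1-\chi_+$. Then $|d\chi_\pm|\le C\kappa/t$. Where $r\le\delta\tau/2$ the frame is $(V^{-1}\partial_\tau,\partial_{y_i})$, and away from these sets $F=O(t^{-2})$. So Proposition 4.1 gives
\begin{equation}\tag{5.3}
F_{0a}=O(t^{-2})\ \text{ everywhere},\qquad F^\mp=O(t^{-2})\ \text{ on the support of }\chi_\pm .
\end{equation}

Let $H^\ell$ be the Sobolev space of a time slice, defined with covariant derivatives, and put
\[
\|u(t)\|_\ell=\|u(t)\|_{H^{\ell+1}}+\|D_tu(t)\|_{H^\ell}.
\]

\stm{Proposition 5.4.} There are constants $C$ and $K\ge1$ such that, for $T\le t\le t'$,
\[
\|u(t)\|_0\le C\,t'^K\|u(t')\|_0+C\int_t^{t'}\bar t^{\,K}\,\|\mathcal Lu(\bar t)\|_{L^2}\,d\bar t .
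\]
The same holds for functions, with $\Box_A$ in place of $\mathcal L$.

\pf Call a term an \textit{error} if it is pointwise $O(t^{-1}\kappa|Du|+t^{-2}|u|)$. Let $\vec u=(u_a)$. By (5.2) and (5.3), the components of $\mathcal Lu$ are, up to errors, $\Box_Au_0$ and $(\Box_A+W^++W^-)\vec u$. On the support of $\chi_\pm$ the term $W^\mp\vec u$ is an error too. Regard $u_0$ as the 4-vector $(u_0,0,0,0)$, so that $u$ has eight components, and let
\[
\Gamma^\pm_a=\gamma_a^\mp\oplus\gamma_a^\pm,\qquad\dot u=D_0u,\qquad Q_\pm=\Gamma_a^\pm D_au ,
\]
where the first summand acts on $u_0$ and the second on $\vec u$. By (3.4), (5.2) and (5.3), on the support of $\chi_\pm$ and up to errors,
\begin{equation}\tag{5.5}
D_0\dot u-(\Gamma^\pm_a)^TD_aQ_\pm=-\mathcal Lu,\qquad D_0Q_\pm-\Gamma_a^\pm D_a\dot u=0 .
\end{equation}
Define vector fields and an energy by
\[
J_\pm=\big(|\dot u|^2+|Q_\pm|^2+t^{-2}|u|^2\big)E_0-2\ip{Q_\pm}{\Gamma_i^\pm\dot u}E_i,\qquad\mathcal E(t)=\sum_\pm\int\chi_\pm\,dt(J_\pm)\,d\mathbf{x} .
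\]
By (3.4), the 3-vector $2\ip{Q_\pm}{\Gamma_i^\pm\dot u}$ has length at most $|\dot u|^2+|Q_\pm|^2$. Since the frame is bounded, $dt(J_\pm)$ is uniformly comparable to $|\dot u|^2+|Q_\pm|^2+t^{-2}|u|^2$.

Because of the zero modes, $\mathcal E$ does not control $Du$ uniformly. We claim that it does so with the weight $\kappa$:
\begin{equation}\tag{5.6}
\int\kappa^2|Du|^2\,d\mathbf{x}\le C\mathcal E .
\end{equation}
The derivatives $D_a'=D_a-(E_at/E_0t)D_0$ are tangent to the time slice, and $\Gamma_a^\pm D'_au=Q_\pm+O(|\dot u|)$. By (3.4),
\[
\sum_\pm\chi_\pm|\Gamma_a^\pm D_a'u|^2=\sum_a|D_a'u|^2+\ip{D'_au}{S_{ab}D'_bu},
\]
where the matrices $S_{ab}=-S_{ba}$ are bounded and have derivatives $O(1/t)$. Multiply by $\kappa^2$ and integrate the last term by parts. Second derivatives occur only as commutators $[D'_a,D'_b]u=O(|F||u|+t^{-1}|D'u|)$. By (5.1), the integral of that term is at most
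\[
C\int\big(t^{-2}|u|^2+t^{-1}\kappa|u||D'u|\big)\,d\mathbf{x}
\]
in absolute value. Absorbing $\kappa|D'u|$ proves (5.6).

Now differentiate $\mathcal E$ by the divergence theorem. The principal part of the divergence of $J_\pm$ is twice the inner product of the left sides of (5.5) with $(\dot u,Q_\pm)$; the terms with $a=4$ cancel, since $[\Phi,\cdot\,]$ is skew. By (5.6), an error has $L^2$ norm at most $Ct^{-1}\mathcal E^{1/2}$. Derivatives of $E$ and of $t^{-2}|u|^2$ contribute $O(\mathcal E/t)$. So do the derivatives of $\chi_\pm$, by (5.6), since $\kappa$ is bounded below on their support. Hence
\[
|\mathcal E'|\le Ct^{-1}\mathcal E+C\|\mathcal Lu\|_{L^2}\,\mathcal E^{1/2}.
\]
Finally $C^{-1}t^{-1}\|u\|_0\le\mathcal E^{1/2}\le C\|u\|_0$, because $\kappa\ge1/t$. Gronwall's inequality gives the result for $\mathcal L$. For $\Box_A$, keep only the component $u_0$. \done

\stm{Corollary 5.7.} Let $K_\ell=(\ell+1)(K+1)$ and $\nu>2K_\ell$. If $\|f(t)\|_{H^\ell}\le t^{-\nu}$ for $t\ge T$, then $\mathcal Lu=f$ has a unique solution with $t^K\|u(t)\|_0\to0$. It satisfies
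\[
\|u(t)\|_\ell\le Ct^{K_\ell-\nu},
\]
where $C$ does not increase with $T$.

\pf Solve backwards from zero Cauchy data at time $t'$. Proposition 5.4 gives the bound for $\ell=0$, uniformly in $t'$. The commutator of $\mathcal L$ with $\ell$ spatial covariant derivatives (in standard coordinates), applied to $u$, has $L^2$ norm at most $C\|u\|_{\ell-1}$. So the bound follows for all $\ell$ by induction. The difference of the solutions for $t'<t''$ has source $f$ restricted to $[t',t'']$, whose norm is at most $t'^{-1}t^{1-\nu}$. Hence the solutions converge as $t'\to\infty$. Uniqueness follows from Proposition 5.4. \done

\section{The Existence Theorem}

We look for a solution of (1.1) of the form $A+u$. Put $\varphi=D^Iu_I$, and consider first the equation
\begin{equation}\tag{6.1}
Y(A+u)+D\varphi+[u,\varphi]=0 .
\end{equation}
This is a semilinear wave equation,
\begin{equation}\tag{6.2}
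\mathcal Lu=-Y(A)-\mathcal N(u),
\end{equation}
where $\mathcal N(u)$ is a sum of terms of the forms $[u,Du]$ and $[u,[u,u]]$. By the inequalities of Kato and Sobolev, $H^\ell$ is an algebra for $\ell\ge2$, uniformly in $t$. So if $\|u\|_\ell,\|\tilde u\|_\ell\le1$, then
\begin{equation}\tag{6.3}
\|\mathcal N(u)-\mathcal N(\tilde u)\|_{H^\ell}\le C\big(\|u\|_\ell+\|\tilde u\|_\ell\big)\|u-\tilde u\|_\ell .
\end{equation}

\stm{Proposition 6.4.} For $T$ large, (6.1) has a smooth solution on $\{t\ge T\}$ for which every norm $\|u(t)\|_\ell$ decays faster than any power of $t$. For this solution $\varphi=0$.

\pf Fix $\ell\ge2$ and $\nu>K_\ell$, and consider the ball $\sup_{t\ge T}t^\nu\|u(t)\|_\ell\le1$. On it the right side of (6.2) is $O(t^{-2\nu})$ in $H^\ell$. Compose it with the inverse of $\mathcal L$ from Corollary 5.7. By (6.3), the resulting map has size and Lipschitz constant $O(T^{K_\ell-\nu})$ on the ball. For large $T$ it therefore has a unique fixed point.

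Take the solution obtained for $\ell=2$ and one value of $\nu$. By uniqueness, it agrees for late times with those obtained for larger $\ell$ and $\nu$. This gives the decay. Since $u$ and $Du$ are bounded, higher regularity persists back to $t=T$.

The divergence of (6.1) with respect to $A+u$ is $\Box_{A+u}\varphi=0$. Hence $\|\Box_A\varphi\|_{L^2}\le Ct^{-K-2}\|\varphi\|_0$. Also $\|\varphi(t)\|_0$ decays rapidly, second time derivatives of $u$ being given by (6.2). Letting $t'\to\infty$ in Proposition 5.4, we get
\[
\|\varphi(t)\|_0\le C\int_t^\infty\bar t^{\,-2}\|\varphi(\bar t)\|_0\,d\bar t ,
\]
and so $\varphi=0$. \done

We can now prove the theorem of Section 1.

\stm{\underline{Theorem.}} The configuration $A+u$ is a smooth finite energy solution of (1.1), with $|\Phi|\to1$ at spatial infinity. It converges to the prescribed monopoles, on the paths (1.4), in the sense stated in Section 1.

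\pf By Proposition 6.4, $A+u$ solves (1.1). Since $u$ decays rapidly in every Sobolev norm, it suffices to check the other assertions for $A$.

Outside the cones, the Higgs field is $(1-\sum1/r_j)N$ modulo $S^{2,2}$. So $|\Phi|\to1$ at spatial infinity, and the magnetic charge is that of the Dirac field, $\sum\sigma_j$. The bound $|F|\le C\rho^{-2}$ shows that the energy is finite, and that the second integral in (1.5) is $O(1/t)$.

Choose $\delta_0$ so that $B_j(t)$ lies in the region $r\le\delta\tau$, where $x=z(\tau)+y_ie_i(\tau)$. There (2.1) and $A-A^\circ\in S^{2,2}$ give
\[
A-M=O(t^{-1}),\qquad F-F(M)=O(t^{\epsilon-1}\rho^{-2}+t^{-2}).
\]
The frame $e_\mu(\tau)$ differs from the rest frame of $v_j$ by $O(1/t)$, and $z$ differs from (1.4) by $O(t^{\epsilon-1})$. So the spatial rest coordinates $\tilde y$ of $M_{j,t}$ satisfy, on $B_j(t)$,
\[
\tilde y-y=O(t^{\epsilon-1}+\rho/t),\qquad d\tilde y-dy=O(1/t).
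\]
It follows that
\[
A-M_{j,t}=O(t^{\epsilon-1}),\qquad F-F_{j,t}=O(t^{\epsilon-1}\rho^{-2}+t^{-2}).
\]
The square of the last expression has integral $O(1/t)$ over $B_j(t)$. This proves (1.5). \done

\end{document}
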